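# A Central Limit Theorem for Weyl Sums of Random Forms of Degree at Least Three

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the limiting distribution of the Weyl sum of a random homogeneous form of degree at least three in two or more variables. For quadratic forms the limit is known and has heavy tails. In higher degree, no automorphic structure is available and the normalized high moments diverge, so neither homogeneous dynamics nor the method of moments applies. We show that the normalized sum converges to the standard complex Gaussian distribution, and that this remains true with arbitrary bounded weights of positive density. The result follows from a rigidity theorem: an ergodic stationary field whose spectrum lies on the cone over the twisted cubic is Gaussian, under a fourth-moment condition on its narrow sectors. The proof selects an extremal counterexample, shows that it has very few large-scale patterns up to linear changes of variable, and derives a contradiction from commutators of the resulting approximate symmetries.

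## 1 Introduction

Exponential sums with polynomial phases are a basic tool of analytic number theory. Their extreme values and mean values have been studied for a century, but much less is known about the distribution of their typical values. Let $F$ be a real form of degree $d$ in $q$ variables, and consider

$$\sum_{v\in\{1,\dots,P\}^q}e(F(v)),\qquad e(t)=e^{2\pi i t}.\tag{1.1}$$

Our aim is to find the limiting distribution of (1.1), divided by $P^{q/2}$, when the coefficients of $F$ are random and $P\to\infty$. The number of random coefficients stays fixed while the number of terms grows.

Existing results fall into two classes. The first concerns quadratic phases, where the sum is a theta function. Limit laws were obtained by Jurkat and van Horne (1981), Marklof (1999), Götze and Gordin (2004), and Cellarosi and Marklof (2016). Closest to the present work, Griffin, Marklof and Osman (2026) proved a limit law for the modulus of the sum attached to a random quadratic form and showed that it has heavy tails. The known proofs use the modular transformation law, which has no counterpart in higher degree.

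The second class concerns mean values. Vaughan and Wooley (1998) discussed the expectation that low moments of $\sum_{n\le P}e(\alpha n^d)$ are Gaussian. Essentially sharp moment bounds for complete polynomial systems were proved by Wooley (2016), Bourgain, Demeter and Guth (2016), and Guo and Zhang (2019). Chen, Kerr, Maynard and Shparlinski (2023) used second and fourth moments to show that almost every one-variable Weyl sum has square-root size infinitely often. However, moments cannot identify the limit of (1.1), because a small neighbourhood of $F=0$ makes all sufficiently high normalized moments diverge. To our knowledge, no limit law was known for forms of any degree $d\ge3$.

This paper proves that the limit is Gaussian for every $d\ge3$ and $q\ge2$. The problem does not reduce to a limit law in one variable: a binary form gives $P$ one-variable sums driven by the same $d+1$ coefficients. Instead, we perturb four coefficients at their natural scale. This produces a stationary field on $\mathbb R^4$ with spectrum on a two-dimensional cone. We show that the part of this field in one sector of the cone is uncorrelated with exponentials of the remaining part. Gaussianity then follows by an argument in the style of Stein (1972). The only arithmetic input is an elementary fourth-moment count.

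Our rigidity theorem is of the same kind as that of Foiaș and Strătilă (1968) for Kronecker sets. Passing from a trigonometric polynomial to a local random field follows Bourgain (2014). The proof also borrows the $L^4$ orthogonality argument of Fefferman and Córdoba (see Córdoba, 1977), Ratner's (1983) comparison of nearby orbits, the transport of Wigner measures (Gérard, 1991), velocity averaging (Golse, Lions, Perthame and Sentis, 1988), and the commutator argument of Bieberbach and Zassenhaus (see Tao, 2014).

Section 2 introduces the stationary fields and computes their fourth moments. Section 3 states the rigidity theorem and the central limit theorem. Section 4 concludes. All proofs are given in the Supplementary Material below.

## 2 Stationary fields on the cubic cone

Let $\mathcal P_k$ be the space of real polynomials in $t$ of degree at most $k$, and put $U=\mathcal P_3$. Fix compact intervals $\Lambda\subset(0,\infty)$ and $J\subset\mathbb R$. For $I\subset\mathbb R$, let

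$$\Gamma(I)=\{p\mapsto\lambda p(x):\ \lambda\in\Lambda,\ x\in I\cap J\}\subset U^*.$$

A *system* is a standard probability space $(X,\mu)$ with a measure-preserving action $(\omega,u)\mapsto\omega u$ of $U$. The *field* of a function $f$ is $u\mapsto f(\omega u)$. We call $f\in L^2(X)$ a *wave* if its spectral measure is carried by $\Gamma(J)$. The coordinates $x$ and $\lambda$ act on waves as bounded commuting self-adjoint operators. We write $\sigma_f$ for the spectral measure of $f$ with respect to $x$.

For each $m\ge0$, take a finite smooth partition of unity $\{\chi_I\}$ on $J$, indexed by dyadic intervals of length $2^{-m}$, with $\chi_I\ge0$ supported in $3I$. The wave $f_I=\chi_I(x)f$ is a convolution of $f$ with a Schwartz function on $U$. Fix $0<\eta<1$, and call a wave *dispersed* if

$$\mathcal N(f)=\sum_{m\ge0}2^{\eta m}\sum_{|I|=2^{-m}}E|f_I|^4<\infty .$$

Dispersed waves form a linear subspace of $L^4$ that is stable under convolution with Schwartz functions. They satisfy $\sigma_f(I)\le C_f|I|^{\eta/2}$. Let $\mathcal H(X)$ be their closure in $L^2$. The operator $x$ has no eigenvectors in $\mathcal H(X)$.

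**Lemma 2.1.** *In an ergodic system, all $f_1,\dots,f_4\in\mathcal H(X)$ satisfy*

$$E[f_1f_2\bar f_3\bar f_4]=\langle f_1,f_3\rangle\langle f_2,f_4\rangle+\langle f_1,f_4\rangle\langle f_2,f_3\rangle .$$

**Corollary 2.1.** *In an ergodic system, let $W\in L^2$ be real. Then $(h,h')\mapsto E[(W-EW)\operatorname{Re}h\operatorname{Re}h']$ is a Hilbert–Schmidt form on the real Hilbert space $\mathcal H(X)$. Its Hilbert–Schmidt norm is at most an absolute constant times $\|W\|_2$.*

## 3 Main results

### 3.1 Gaussian rigidity

The main step is the following decorrelation property.

**Theorem 3.1.** *Let $f_1,f_2$ be dispersed waves in a system, with $\sigma_{f_1}$ and $\sigma_{f_2}$ supported in disjoint compact sets. Then*

$$E\big[\operatorname{Re}f_1\;e^{i\operatorname{Re}f_2}\big]=0 .$$

Together with Lemma 2.1, it determines the law of a wave.

**Theorem 3.2.** *In an ergodic system, the field of every dispersed wave is a circularly symmetric complex Gaussian field.*

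**Remark 1.** The dispersion condition cannot be dropped. A compensated Poisson sum of profiles $p\mapsto\phi(p(x_i)-y_i)$, with $\hat\phi$ supported in $\Lambda$, is an ergodic wave that is not Gaussian.

### 3.2 Limiting distribution of Weyl sums

Fix $d\ge3$ and $q\ge2$, and define

$$S_P(F)=\Big(\sum_v|c_{P,v}|^2\Big)^{-1/2}\sum_{v\in\{1,\dots,P\}^q}c_{P,v}\,e(F(v)).$$

We impose two conditions.

(A1) The complex weights are deterministic, $|c_{P,v}|\le1$, and $\sum_v|c_{P,v}|^2\ge c_0P^q$ for a fixed $c_0>0$.

(A2) The coefficient vector of $F$, taken modulo one, has a fixed absolutely continuous distribution.

Condition (A1) covers (1.1), sums over arbitrary sets of positive density, and arbitrary unimodular twists.

**Theorem 3.3.** *Under (A1) and (A2), as $P\to\infty$,*

$$S_P(F)\longrightarrow\mathcal Z\quad\text{in distribution},$$

*where $\mathcal Z$ has density $\pi^{-1}e^{-|z|^2}$ on $\mathbb C$.*

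**Corollary 3.1.** *Assume (A1).*

*(1) For $0<s<4$, we have $\int|S_P(F)|^s\,dF\to\Gamma(1+s/2)$, where the integral is over the torus of coefficients and $\Gamma$ is Euler's function. In particular, the $L^1$ norm of (1.1) is asymptotic to $\frac{\sqrt\pi}{2}P^{q/2}$.*

*(2) For almost every $F$, the sequence $(S_P(F))_P$ is dense in $\mathbb C$.*

**Remark 2.** The restriction $d\ge3$ is necessary, by the theorem of Griffin, Marklof and Osman (2026).

## 4 Conclusion

We have shown that Weyl sums of random forms in at least two variables are asymptotically Gaussian in every degree above two. The cause is geometric: under a mild fourth-moment condition, the cone over the twisted cubic carries no other ergodic field. Our argument uses compactness and gives no rate of convergence. It also does not cover $q=1$, where the form has a single coefficient. That case, the one considered by Vaughan and Wooley (1998), remains open.

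# Supplementary Material

The letters $C,c$ denote positive constants that may change from line to line, and $B_R$ is the ball of radius $R$ about the origin. Sections S2–S7 prove Theorem 3.1 by contradiction.

## S1 Proofs of Lemma 2.1 and Corollary 2.1

Let the $f_i$ be dispersed, and expand each in the partition of level $m$. Evaluations at four distinct points are linearly independent on $U$, and $\lambda>0$. Hence

$$E[f_{1,I_1}f_{2,I_2}\bar f_{3,I_3}\bar f_{4,I_4}]=0$$

unless $3I_1$ meets $3I_3$ and $3I_2$ meets $3I_4$, or the same holds with $I_3,I_4$ exchanged.

The terms whose four intervals lie within $20\cdot2^{-m}$ of one another contribute $O(2^{-\eta m})$, by Hölder's inequality. In any other term of the first kind, the spectra of $f_{1,I_1}\bar f_{3,I_3}$ and $\bar f_{2,I_2}f_{4,I_4}$ meet at most in $0$. By ergodicity, the term equals $\langle f_{1,I_1},f_{3,I_3}\rangle\langle f_{2,I_2},f_{4,I_4}\rangle$. The second kind is symmetric. Letting $m\to\infty$ gives the identity. It implies $\|f\|_4^4=2\|f\|_2^4$, so it extends to $\mathcal H(X)$.

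For an orthonormal basis $(e_i)$ of $\mathcal H(X)$, the functions $e_i\bar e_j-\delta_{ij}$ are therefore orthonormal. The functions $e_ie_j$ with $i\le j$ are orthogonal, with norm at most $\sqrt2$. Bessel's inequality gives the corollary. ∎

## S2 An extremal counterexample and its symmetries

Suppose that Theorem 3.1 fails for a pair supported over disjoint compact sets $I_1,I_2$. For a suitable $\theta_0$, the function

$$\varphi(f)=\operatorname{Re}f_1\,\cos(\operatorname{Re}f_2+\theta_0)$$

has positive mean. For small $\kappa>0$, the quantity

$$E\varphi(f)-\kappa\sum_{i=1}^2\big(E|f_i|^2+\mathcal N(f_i)\big)\tag{S.1}$$

is then positive as well.

Maximize (S.1) over all laws of stationary pairs of fields with spectra in $\Gamma(I_1)$ and $\Gamma(I_2)$. Along a maximizing sequence, the fields and their derivatives have bounded fourth moments, so the laws are tight. The first term passes to the limit, and the penalty is lower semicontinuous. Thus a maximizer exists. Since (S.1) is affine in the law, some maximizer is ergodic. Fix one. A pair of functions whose field has this law is called a *copy*.

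**Lemma S1.** *There is $\varepsilon_0>0$ with the following property. In any ergodic system, the copies within $L^2$ distance $3\varepsilon_0$ of a given copy can be covered by $C(\delta)$ balls of radius $\delta$, for every $\delta>0$. The bound $C(\delta)$ does not depend on the system.*

*Proof.* Let $\psi',\psi''$ be copies near the copy $\psi$, and put $h=\psi''-\psi'$. On the segment joining them, (S.1) is maximal at both ends. Compare the one-sided derivatives there. Since $\mathcal N$ is convex,

$$2\kappa\|h\|^2\le\int_0^1E\,\varphi''(\psi'+th)[h,h]\,dt,$$

where

$$\varphi''(f)[h,h]=-2\sin(\operatorname{Re}f_2+\theta_0)\operatorname{Re}h_1\operatorname{Re}h_2-\varphi(f)(\operatorname{Re}h_2)^2 .$$

By Lemma 2.1, replacing $\psi'+th$ by $\psi$ costs at most $C\varepsilon_0\|h\|^2$. The means of the two coefficients contribute a nonpositive amount, since $E[\operatorname{Re}h_1\operatorname{Re}h_2]=0$ and $E\varphi(\psi)>0$.

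For small $\varepsilon_0$, Corollary 2.1 therefore gives $\kappa\|h\|^2\le\langle Kh,h\rangle$. Here $K$ is a symmetric operator determined by $\psi$, with uniformly bounded Hilbert–Schmidt norm. Its spectral projection $\Pi$ for $[\kappa/2,\infty)$ has bounded rank, and $\|h\|\le C\|\Pi h\|$. The covering bound follows. ∎

We use two classical theorems.

- **Gleason–Yamabe** (see Tao, 2014). Given a neighbourhood of the identity in a locally compact group, there are an open subgroup $G_1$ and a compact normal subgroup $K_1$ of $G_1$, contained in that neighbourhood, such that $G_1/K_1$ is a Lie group.
- **Mackey (1962) and Varadarajan (1963).** A continuous action of a second countable locally compact group on the measure algebra of a standard probability space is realized by a continuous action on a compact metric space.

Given a closed subspace $\mathcal H\subset L^2(X)$ and a self-joining $\nu$, define a contraction $T_\nu$ of $\mathcal H$ by

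$$\langle T_\nu f',f\rangle=\int f'(\omega')\overline{f(\omega)}\,d\nu(\omega,\omega').$$

**Proposition S2.** *There are an ergodic system on a compact metric space $X$, a Lie group $G$ acting continuously on $X$ and preserving $\mu$, and a closed $G$-invariant space $0\ne\mathcal H\subset\mathcal H(X)$, with the following properties.*

*(i) The action of $U$ is given by a central homomorphism $U\to G$, and $G$ acts faithfully on $\mathcal H$.*

*(ii) There is a measure $\sigma$ with $\sigma(I)\le C|I|^{\eta/2}$ such that the vectors satisfying $\sigma_f\le C_f\sigma$ are dense in $\mathcal H$.*

*(iii) If $\nu_j$ are $U$-ergodic self-joinings and $T_{\nu_j}\to\mathrm{Id}$ strongly, then $T_{\nu_j}\in G$ for large $j$, and $T_{\nu_j}\to\mathrm{Id}$ in $G$.*

*Proof.* Start with an ergodic system containing a copy $\psi$. Let $\mathcal M_l$ be the set of copies joined to $\psi$ by a chain of copies with at most $l$ steps, each shorter than $\varepsilon_0$. Put $\mathcal M=\bigcup_l\mathcal M_l$. By Lemma S1, the $\delta$-separated subsets of $\mathcal M_l$ have size bounded independently of the system.

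Enumerate the pairs $(l,\delta)$ with $1/\delta\in\mathbb N$. For each in turn, pass to an ergodic extension that maximizes this size. In the inverse limit, no further ergodic extension enlarges $\mathcal M$. Now replace the system by the factor generated by $\mathcal M$. The property persists, because any ergodic extension of the factor has an ergodic joining over it with the previous system.

Let $\nu$ be an ergodic self-joining with $\|\psi(\omega)-\psi(\omega')\|_{L^2(\nu)}<\varepsilon_0$. Its two coordinates give the same set $\mathcal M$, and hence the same $\sigma$-algebra. So $\nu$ is the graph of an automorphism commuting with $U$.

Let $\mathcal V$ be the set of automorphisms $g$ commuting with $U$ that satisfy $\|g\psi-\psi\|\le\varepsilon_0/2$. Both $g$ and $g^{-1}$ map $\mathcal M_l$ isometrically into the totally bounded set $\mathcal M_{l+1}$. Hence $\mathcal V$ is compact in the strong operator topology, and the centralizer of $U$ is locally compact.

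Choose $G_1$ and $K_1$ so that $K_1$ moves $\psi$ by less than $\min(\varepsilon_0/8,\|\psi\|/2)$. The $K_1$-average $\psi_*$ of $\psi$ is nonzero. Let $\mathcal H$ be the closed $G_1$-invariant space generated by its two components. Let $X$ be the factor generated by $\mathcal H$, and let $G$ be the quotient of $G_1$ that acts faithfully on $\mathcal H$. Then (i) holds, and (ii) holds with $\sigma=\sigma_{\psi_1}+\sigma_{\psi_2}$.

For (iii), lift $\nu_j$ to an ergodic self-joining of the larger system. For large $j$, the lift is the graph of some $g_j\in\mathcal V$. Any limit point $g$ fixes $\mathcal H$ pointwise. Along the corresponding subsequence, the operators $g_jg^{-1}$ agree with $g_j$ on $\mathcal H$ and tend to the identity. They therefore lie in $G_1$ eventually. ∎

We write $(gf)(\omega)=f(\omega g)$. The Lie algebra $\mathfrak g$ is identified with the self-adjoint generators $A$ of the groups $e^{itA}\subset G$, acting on smooth vectors. These commute with $x$ and $\lambda$. An element $p\in U$ corresponds to $\lambda p(x)$.

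## S3 An abelian subalgebra without biderivations

**Families.** Let $V$ be a finite-dimensional real space of operators commuting with $x$, or of multilinear maps with such values. A *family* is a nonzero linear map $E:\mathcal P_k\to V$. We extend it $\mathbb R[x]$-linearly. Its *order* is the largest $r$ with $E((t-x)^r)\ne0$, and its *depth* is $k-2r$. Taylor's formula gives

$$E(h)=\sum_{a\le r}\frac{h^{(a)}(x)}{a!}E((t-x)^a).$$

The kernel of $E$ has dimension at most $r$. Otherwise a nonzero Wronskian polynomial in $x$ would annihilate every coefficient, which is impossible because $x$ has no eigenvectors. Hence depths are bounded by $\dim V$.

**Lemma S3.** *Let $Q:\mathcal P_{k_1}\times\mathcal P_{k_2}\to V$ be bilinear and nonzero. Suppose that $Q((t-x)^a,(t-x)^b)=0$ whenever $a+b>j$. Then some $V$-valued family has depth at least $k_1+k_2-2j$.*

*Proof.* By the Clebsch–Gordan decomposition, $\mathcal P_{k_1}\otimes\mathcal P_{k_2}$ is spanned by the images of the linear maps

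$$\iota_\tau:(t-y)^{k_1+k_2-2\tau}\mapsto(t-t')^\tau(t-y)^{k_1-\tau}(t'-y)^{k_2-\tau},\qquad y\in\mathbb R.$$

Differentiation in $y$ shows that $\iota_\tau(t-y)^i$ is homogeneous of degree $i+\tau$ in $t-y$ and $t'-y$. So a nonzero $Q\circ\iota_\tau$ has order at most $j-\tau$. ∎

Fix a $\mathfrak g$-valued family $E:\mathcal P_k\to\mathfrak g$ of maximal depth $\Delta=k-2r$. The inclusion of $U$ has depth $3$, so $\Delta\ge3$. Lemma S3 applied to $i[E(h),E(h')]$ shows that $N_0=E(\mathcal P_k)$ is abelian.

**Strata.** Write $\xi\in N_0^*$ for the joint spectral variable. For $0\le s\le r$, let $\mathcal H_s$ be the spectral subspace on which $s$ is the largest index with $\xi(E((t-x)^s))\ne0$. Let $\mathcal H_{-1}$ be the subspace on which $\xi=0$.

For $s\ge0$, the determinant $H_s=\det(\xi(E(t^{a+b})))_{0\le a,b\le s}$ does not vanish on $\mathcal H_s$. Indeed, the matrix is antitriangular in the basis $(t-x)^a$. The equations $\xi(E(t^b(t-x)^{s+1}))=0$, $0\le b\le s$, then determine $(t-x)^{s+1}$ by Cramer's rule. Consequently,

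$$x=X_s(\xi)\quad\text{on }\mathcal H_s,\tag{S.2}$$

where $H_sX_s$ is a polynomial.

**Derivations.** Let $N\supset N_0$ be an abelian subalgebra that vanishes on $\mathcal H_{-1}$. Let $(n_i)$ be a basis and $\mathfrak c(N)$ the centralizer of $N$. A *relation on $\mathcal H_s$* is a polynomial $\Theta$ such that $\Theta(n)=0$ on $\mathcal H_s$. A *derivation* is a linear map $\delta:N\to\mathfrak c(N)$ such that

$$\sum_i(\partial_i\Theta)(n)\,\delta n_i=0\quad\text{on }\mathcal H_s$$

for every $s$ and every relation $\Theta$ on $\mathcal H_s$. Its values vanish on $\mathcal H_{-1}$. Derivations of $U$ are defined in the same way, using the relations of $U$ on all of $\mathcal H$. These identities involve symmetric operators, so they can be checked on any dense set of vectors that are smooth for the centralizer of $N_0$.

Applying $\delta$ to $E((t-X_s)^b)=0$ gives

$$(\delta E)((t-x)^b)=b\,E((t-x)^{b-1})\,\delta X_s\quad\text{on }\mathcal H_s,\qquad b>s.\tag{S.3}$$

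Here and below, denominators are cleared by powers of the injective operator $H_s$. Thus $\delta E$ has order at most $r+1$. In the same way, a derivation of $U$ has order at most $1$.

A *biderivation* of $N$ is a bilinear map $U\times N\to\mathfrak c(N)$ or $N\times N\to\mathfrak c(N)$ that is a derivation in each argument. According to its type, let $E'$ be the inclusion of $U$ or the family $E$. Denote the degree, order and depth of $E'$ by $k'$, $r'$ and $\Delta'\ge3$. The *symbol* of the biderivation $Q$ is

$$Q\big(E'((t-x)^{r'+1}),\,E((t-x)^{r+1})\big).$$

**Lemma S4.** *If every $D_h=Q(E'(h),\cdot)$ maps $N$ into $N$, then the symbol of $Q$ is zero.*

*Proof.* Put $j=r'+1$ and $X=X_r$. Let $W$ be an irreducible component of the complex variety defined by the relations on $\mathcal H_r$. Since $H_r$ is not a zero divisor modulo these relations, it does not vanish identically on $W$.

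The linear flow of $D_h$ preserves the variety and hence $W$. So $D_h$ acts on the finite-dimensional image $N_W$ of $N\otimes\mathbb C$ in $\mathbb C[W]$. On $\{H_r\ne0\}$ we can write

$$D_h=\sum_{a\le j}h^{(a)}(X)V_a$$

with regular vector fields $V_a$. By (S.3), it suffices to show that $V_jX=0$ on every $W$. We may assume that $X$ is not constant on $W$.

Fix $\xi_0\in W$ with $H_r(\xi_0)\ne0$. Let $x_0=X(\xi_0)$, and let $\mathfrak m$ be the maximal ideal of the local ring at $\xi_0$. Take $h=(t-x_0)^b$ with $b>j$. Then $D_h$ is $(X-x_0)^{b-j}$ times a regular vector field.

If $b\ge j+2$, it acts as zero on $\mathfrak m/\mathfrak m^2$. If $b=j+1$, it acts there with rank at most one and trace $w=(j+1)!\,(V_jX)(\xi_0)$. By Krull's intersection theorem, every eigenvalue on $N_W$ occurs on some $\mathfrak m^i/\mathfrak m^{i+1}$. So the eigenvalues on $N_W$ vanish in the first case, and lie in $\{0,w,2w,\dots\}$ in the second.

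Since $k'\ge j+2$, the trace of $D_h$ on $N_W$ vanishes for $h=(t-x_0)^{k'}$. These polynomials span $\mathcal P_{k'}\otimes\mathbb C$ as $\xi_0$ varies, so the trace vanishes for all $h$. Therefore $D_h$ is nilpotent on $N_W$ for $b=j+1$ as well. The space $\mathfrak m/\mathfrak m^2$ is a quotient of $N_W$, so $w=0$. ∎

**Proposition S5.** *There is an abelian $N\supset N_0$, obtained from $N_0$ by repeatedly adjoining the values of derivations, such that every biderivation of $N$ is zero and every derivation of $N$ takes values in $N$.*

*Proof.* Call $N$ *good* if every biderivation with zero symbol is zero. The algebra $N_0$ is good: otherwise Lemma S3, with $j=r+r'+1$, would give a family of depth at least $\Delta+\Delta'-2>\Delta$. Since $\dim\mathfrak g<\infty$, it suffices to enlarge every good $N$ that fails the conclusion to a larger good algebra.

We use the following observation. Suppose that $N^+$ is abelian and contains $N+\delta N$. Let $\delta^+$ be a derivation of $N^+$ that vanishes on $N$. Then $\delta^+\delta$ is a derivation of $N$, as we see by applying $\delta^+$ to the relation $\sum_i(\partial_i\Theta)(n)\delta n_i$. Moreover, by (S.2), $\delta^+$ preserves $\mathbb R[x]$-linear relations.

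*Case 1: $N$ has nonzero biderivations.* Choose a family $h\mapsto Q_h$ of biderivations whose depth $\Delta_Q$ is maximal over both types. Put

$$\delta_{h,h'}=Q_h(E'(h'),\cdot),\qquad N^+=N+\sum_{h,h'}\delta_{h,h'}N .$$

Lemma S4 and goodness give $N^+\ne N$.

Let $L$ be any linear map from the span of the $\delta_{h,h'}$ to biderivations of $N$ of one type, and suppose that $L$ preserves $\mathbb R[x]$-linear relations. Then

$$L=0.\tag{S.4}$$

Otherwise Lemma S3, applied to $L\delta_{h,h'}$, would give a family of depth at least $\Delta_Q+\Delta'-2>\Delta_Q$.

Apply (S.4) to $L\delta=i[\delta(\cdot),\delta'(\cdot)]$ for each fixed $\delta'$ in the span. This shows that $N^+$ is abelian.

Now let $Q$ be a biderivation of $N^+$ with zero symbol. Its restriction to $U\times N$ or $N\times N$ vanishes, because $N$ is good. By the observation, (S.4) applies to $L\delta=Q(\cdot,\delta\,\cdot)$. This settles the type $U\times N^+$. For the other type, apply (S.4) next to $Q(\delta\,\cdot,\cdot)$, and then to $Q(\delta'\cdot,\delta\,\cdot)$. Hence $Q=0$, and $N^+$ is good.

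*Case 2: $N$ has no nonzero biderivations.* Take a derivation $\delta$ with $\delta N\not\subset N$, and put $N^+=N+\delta N$. Now (S.4) holds trivially, and the same argument applies. ∎

Fix this $N$. Let $\mathcal C$ be its centralizer in $G$, with Lie algebra $\mathfrak c\supset U+N$. Let $\mathcal A\subset GL(N)$ be the closed group that preserves the ideal of relations on each $\mathcal H_s$. Its Lie algebra $\mathfrak a$ is the space of derivations of $N$.

## S4 Tangent vectors and chords

For $s\ge0$, let $\Sigma_s$ be the set of pairs $(X_s(\xi),\xi)$, where $\xi\in N^*$ satisfies all relations on $\mathcal H_s$ and $H_s(\xi)\ne0$. Put $\Sigma_{-1}=J\times\{0\}$, and let $\Sigma$ be the topological disjoint union of these sets. Different strata have different values of $\xi\circ E$. A *tangent vector* at a point of $\Sigma_s$ is a vector annihilated by the differentials of all relations on $\mathcal H_s$.

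**Lemma S6.** *Let $\Sigma'\subset\Sigma$ be compact. For $\zeta\in N^*\setminus\{0\}$ and $0<\varepsilon<1$, consider the points $(x,\xi)\in\Sigma'$ for which $\zeta$ lies within $\varepsilon|\zeta|$ of either*

- *a tangent vector at $(x,\xi)$, or*
- *a chord $\xi'-\xi$ with $(x',\xi')\in\Sigma'$ and $|x-x'|\le\varepsilon$.*

*Their $x$-coordinates lie in at most $C$ intervals of length $C\varepsilon^c$. The same holds for $U$ and its spectrum.*

*Proof.* There are linear maps $E_1=E,E_2,\dots,E_M:\mathcal P_k\to N$, whose ranges span $N$, with the following property. On each $\Sigma_s$ with $s\ge0$, the function $\xi(E_i((t-x)^k))$ vanishes for $i=1$, and for $i>1$ it is a polynomial in $H_s^{-1}$ and $\xi\circ E_1,\dots,\xi\circ E_{i-1}$.

To construct them, append $\delta E_1,\delta E_2,\dots$ whenever a derivation $\delta$ is adjoined, and apply $\delta$ to the known relations. In the relation for $\delta E_1$, the term containing $\delta X_s$ vanishes because $k-1>r$.

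Put $\pi_i(y)=\zeta(E_i((t-y)^k))$. The norm of this polynomial is comparable to $|\zeta\circ E_i|$. We claim that each point in the lemma satisfies

$$|\pi_i(x)|\le C\varepsilon|\zeta|+C\max_{l<i}|\zeta\circ E_l|\qquad\text{for all }i.\tag{S.5}$$

It suffices to check this when $\zeta$ is itself the tangent vector or the chord.

For a tangent vector, differentiate the relations above. For a chord within one stratum, use their Lipschitz continuity when $i>1$. When $i=1$, use $|\pi_1(x)|\le C|x-x'|^2$ and $|x-x'|\le C|\zeta|$. For a chord between two strata we have $|\zeta\circ E_1|\ge c$. The cases $i>1$ are then trivial, and the same bound on $\pi_1$ applies.

Suppose that $x$ is at distance at least $\delta\le1$ from all roots of all nonzero $\pi_i$. Then $|\pi_i(x)|\ge c\delta^k|\zeta\circ E_i|$. Induction in (S.5) gives $|\zeta|\le C\varepsilon\delta^{-kM}|\zeta|$, so $\delta\le C\varepsilon^{1/(kM)}$. The statement for $U$ is the case $k=3$, $r=0$, $M=1$. ∎

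## S5 Rigidity of the transport equation

Decompose $\mathcal H=\int\mathcal H_z\,dm(z)$ over the joint spectrum $z=(\lambda,x,\xi)$ of $U$ and $N$.

Choose a countable dense set $\mathcal D\subset\mathcal H$ of Gårding vectors for $\mathcal C$, each with compact spectrum in $\Sigma$ and with $\sigma_f\le C_f\sigma$. We take $\mathcal D$ stable under rational complex combinations, the projections onto the $\mathcal H_s$, the operators $\chi_I(x)$, fixed bases of $U$, $N$ and $\mathfrak c$, and a countable dense subgroup of $\mathcal C$.

Let $\mathcal T$ be the set of operators $T_\nu$ of $U$-ergodic self-joinings that commute with $e^{iN}$. It is stable under multiplication by $\mathcal C$. By Proposition S2(iii), there are a finite tuple $\Psi$ from $\mathcal D$ and $\varepsilon_*>0$ such that $A\mapsto A\Psi$ is injective on $\mathfrak c$, and

$$T\in\mathcal T,\ \ \|T\Psi-\Psi\|\le\varepsilon_*\quad\Longrightarrow\quad T=e^{iA},\ \ A\in\mathfrak c,\ \ |A|\le C\|T\Psi-\Psi\|.\tag{S.6}$$

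Let $(A_l)$ be the basis of $\mathfrak c$, and put $\beta(z)=|\Psi(z)|+\sum_l|(A_l\Psi)(z)|$. Every $T\in\mathcal T$ acts by contractions $T_z$ on the fibres, and

$$|(T\Psi-\Psi)(z)|\le C\|T\Psi-\Psi\|\,\beta(z).\tag{S.7}$$

When (S.6) applies, this follows from $T\Psi-\Psi=\int_0^1e^{itA}iA\Psi\,dt$. Otherwise, bound the left side by $2|\Psi(z)|$. The $x$-marginal of $\beta^2dm$ is at most $C\sigma$.

Let $V$ be $U\times N$ or $N$. Let $V_z\subset V$ be the span of the gradients at $z$ of the relations of each factor. A *solution* on a ball in $V$ is a measurable map $y\mapsto T(y)\in\mathcal T$ such that $T_z(y)$ is constant along $V_z$, for almost every $z$ and up to null sets.

Multiplying a solution by the inverse of a $\mathcal C$-valued solution gives a solution. For $D\in\mathfrak a$, the map $(u,n)\mapsto e^{iDn}$ is a solution, by the definition of a derivation.

**Lemma S7.** *Let $L\ge1$, and let $T$ be a solution on $B_{L+1}$. Put $h(y)=T(y)\Psi-\Psi$ and $\tau=\|h\|_{L^2(B_1)}$. Then $\|h(y)\|\le C_L\tau$ almost everywhere on $B_L$. If $\tau$ is small, then $T=e^{iA}$ on $B_L$, where $A$ is uniformly within $C_L\tau^2$ of a map of $C^3$ norm at most $C_L\tau$.*

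*Proof.* We first prove a doubling bound. By Lemma S6 and (S.7), there is $\vartheta>0$ with the following property. For each $y\ne0$, at least half of $\|h(y)\|^2$ comes from those $z$ for which the angle between $y$ and $V_z^\perp$ is at least $\vartheta$.

For such $z$, the affine space $y+V_z$ passes within $|y|\cos\vartheta$ of the origin. Choose $\gamma>0$ with $(1+\gamma)\cos\vartheta\le1-\gamma$. Integrating along these spaces for fixed $z$ gives

$$\int_{B_{(1+\gamma)R}}\|h\|^2\le C\int_{B_R}\|h\|^2 .$$

Hence $\|h\|_{L^2(B_{L+1})}\le C_L\tau$.

Next, let $m_z$ be the probability measure on $V_z$ with a fixed smooth radial profile of small support. Put $M=\int m_z\,\beta^2dm$. Since $h(y,z)=\int h(y+v,z)\,dm_z(v)$, inequality (S.7) gives

$$\|h\|^2\le C\,M*\|h\|^2 .$$

The transform $\hat m_z(\zeta)$ decays rapidly in the distance from $\zeta$ to $V_z^\perp$. Lemma S6 with $\varepsilon$ of order $|\zeta|^{-1/2}$ therefore gives $|\hat M(\zeta)|\le C|\zeta|^{-c}$. So a fixed convolution power of $M$ has a $C^3$ density. We take the support of the profile small enough that this power is supported in $B_{1/4}$. Iterating the last inequality gives the pointwise bound on $B_{L+1/2}$.

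For small $\tau$, we thus have $T=e^{iA}$ with $|A|\le C\tau$. Also

$$h(y,z)=i(A(y)\Psi)(z)+O\Big(\tau^2\sum_{l,l'}|(A_lA_{l'}\Psi)(z)|\Big).$$

Insert this in the averaging identity for $h(y,z)$, take the real inner product with $i(A_l\Psi)(z)$, and integrate in $z$. The real Gram matrix of the $A_l\Psi$ is invertible. Hence $A=M'*A+O(\tau^2)$ for a matrix-valued measure $M'$ with the same support and Fourier decay. Iterating this identity proves the last assertion. ∎

**Proposition S8.** *Let $T$ be a solution on $U\times N$ with $\|T\Psi-\Psi\|_{L^2(B_1\times B_1)}\le\varepsilon$, where $\varepsilon$ is sufficiently small. Then*

$$T(u,n)=e^{iA(u)}e^{iDn}\qquad\text{for almost all }u\in B_1,\ n\in N.$$

*Here $D\in\mathfrak a$ and $|D|\le C\varepsilon$, and $A$ is uniformly within $C\varepsilon^2$ of a map of $C^1$ norm at most $C\varepsilon$.*

*Proof.* By Lemma S7, $T$ takes values within $C\varepsilon$ of the identity of $\mathcal C$ on $B_{10}$. Over $D$ in a small fixed closed ball of $\mathfrak a$, minimize

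$$\operatorname*{ess\,sup}_{u,n,n'\in B_1}\big\|\big(e^{-iDn}T(u,n)-e^{-iDn'}T(u,n')\big)\Psi\big\| .$$

Both the minimum $\tau$ and the minimizer $D$ are $O(\varepsilon)$. We claim that $\tau=0$.

Otherwise, take a sequence of solutions with $\varepsilon\to0$ and $\tau>0$. For a typical $n_0\in B_1$,

$$\tilde T(u,n)=T(u,n_0)^{-1}T(u,n)e^{-iD(n-n_0)}$$

is a solution on $B_5$, and $\|\tilde T\Psi-\Psi\|\le\tau$ on $B_1\times B_1$. By Lemma S7, $\tilde T=e^{i\tilde A}$, and a subsequence of $\tilde A/\tau$ converges uniformly on $B_3$ to a $C^2$ map $A_\infty$.

Passing to the limit in $(\tilde T-\mathrm{Id})f/\tau$ for $f\in\mathcal D$ gives

$$\sum_i(\partial_i\Theta)\,\partial_iA_\infty=0$$

for every relation $\Theta$ of $U$, and for every relation of $N$ on its stratum. So the second derivatives of $A_\infty$ of types $U\times N$ and $N\times N$ are biderivations. Proposition S5 gives $A_\infty(u,n)=A_1(u)+D'n$ with $D'\in\mathfrak a$. Replacing $D$ by $D+\tau D'$ reduces the minimized quantity to $o(\tau)$, a contradiction.

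The formula therefore holds on $B_1\times B_1$. The regularity of $A$ follows from Lemma S7 applied to $e^{-iDn}T$. For almost every fixed $u\in B_1$, the map $n\mapsto e^{-iA(u)}e^{-iDn}T(u,n)$ is a solution on $N$ that equals the identity on $B_1$. By Lemma S7, it equals the identity almost everywhere. ∎

## S6 Large-scale limits and the number of patterns

For $f\in\mathcal D$, the map $g\mapsto f(\omega g)$ is smooth on $\mathcal C$. By Sobolev's inequality, its Lipschitz constant on any compact set belongs to $L^2(X)$. We use the following countable collection of test functions:

- a dense subset of $C(X)$;
- products of at most four elements of $\mathcal D$ and their conjugates;
- the functions $|f-\phi|^2$, with $f\in\mathcal D$ and $\phi$ in the dense subset;
- the squares of the Lipschitz constants above, for a compact exhaustion of $\mathcal C$.

There are $\rho_j,R_j\to\infty$ and sets $Y_j$ with $\mu(Y_j)\ge0.9$ such that

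$$\int w(u,n)\,\phi\big(\omega(\rho_ju+Rn)\big)\,du\,dn\longrightarrow\int w\int\phi\,d\mu,\tag{S.8}$$

uniformly in $\omega\in Y_j$ and $R\ge R_j$, for each test function $\phi$ and each rapidly decreasing continuous $w$.

Indeed, it suffices to treat countably many product weights, including an integrable majorant of polynomial decay. For fixed $\rho$, the pointwise ergodic theorem for $N$ gives a limit as $R\to\infty$. This limit tends in $L^1$ to the right side as $\rho\to\infty$, because $U$ is ergodic. Egorov's theorem and a diagonal argument give (S.8).

**Lemma S9.** *Let $\omega_j,\omega_j'\in Y_j$ and $r_j\ge R_j$, and let $g_j,g_j'\to\mathrm{Id}$ in $\mathcal A$. Along a subsequence, the images of Lebesgue measure under*

$$y=(u,n)\mapsto\big(y,\ \omega_j(\rho_ju+r_jg_jn),\ \omega_j'(\rho_ju+r_jg_j'n)\big)$$

*converge vaguely to $dy\otimes\nu_y$, and $T(y)=T_{\nu_y}$ is a solution on $U\times N$.*

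*Proof.* By (S.8), $\nu_y$ has marginals $\mu$. Shifting $y$ by $(u/\rho_j,n/r_j)$ shows that $\nu_y$ is invariant under $U+N$, so $T(y)$ commutes with $U+N$. The tests $|f-\phi|^2$ allow us to pass to the limit in products of two elements of $\mathcal D$.

For $f,f'\in\mathcal D$, put $\Phi(u,n)=f(\omega_j(u+g_jn))$ and $\Phi'(u,n)=f'(\omega_j'(u+g_j'n))$.

*Transport.* Let $f,f'\in\mathcal H_s$, and let $\Theta$ be a relation on $\mathcal H_s$. Since $\mathcal A$ preserves relations, $\Theta(-i\partial_n)$ annihilates $\Phi$ and $\Phi'$. Write

$$\Theta(\xi')-\Theta(\xi)=\sum_i(\xi_i'-\xi_i)\Theta_i(\xi',\xi),\qquad\Theta_i(\xi,\xi)=\partial_i\Theta(\xi).$$

The bidifferential expressions in $\Phi',\bar\Phi$ with symbols $\Theta_i$ form a divergence-free vector field. Its weak limit gives

$$\sum_i\partial_{n_i}\langle T(y)(\partial_i\Theta)f',f\rangle=0 .$$

The relations of $U$ are treated in the same way. By density of $\mathcal D$, the operator $T_z(y)$ is constant along $V_z$.

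*Ergodicity.* It remains to show that $T(y)\in\mathcal T$. Let $\mathsf A_\delta$ be averaging in $u$ against a dilated Schwartz probability density whose transform is supported in $B_\delta$. Fix a level $m$. For small $\delta$,

$$\mathsf A_\delta(\Phi'\bar\Phi)=\sum_{|I|=2^{-m}}a_I,\qquad a_I=\mathsf A_\delta(\Phi'_{I^+}\bar\Phi_I),$$

where $\Phi'_{I^+}$ is the sum of boundedly many pieces near $I$. Put $w_I=\sigma(CI)+2^{-m}$, so that $\sum_Iw_I\le C$. By Lemma 2.1 and (S.8), the limiting mean square of $a_I$ is at most $Cw_I^2$.

Rescale to the variable $y$, and multiply by a Schwartz function $\chi$ with compactly supported transform. Consider a frequency of size at least $C2^m$. One of its two components is of comparable size. Apply Lemma S6 to chords in that component, noting that $g_j,g_j'$ move the spectra within a compact subset of $\Sigma$ and change $x$ by $o(1)$. For large $j$, the intervals $I$ that contribute to this frequency satisfy $\sum w_I\le C2^{-cm}$.

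Weighted Cauchy–Schwarz and Plancherel's theorem now bound the limiting squared $L^2$ norm of the high-frequency part by $C2^{-cm}$. A subsequence of the low-frequency parts converges locally uniformly to a function of $y$. Therefore

$$\int|\chi(y)|^2\operatorname{Var}_{\nu_y}\big(\mathsf A_\delta(\bar f\otimes f')\big)\,dy\le C2^{-cm}.$$

Let $\delta\to0$, and then $m\to\infty$. For almost every $y$, almost every $U$-ergodic component of $\nu_y$ has the operator $T(y)$. These components are joinings because $\mu$ is ergodic. ∎

For fixed $j$, write $\rho=\rho_j$, and let $\|\cdot\|_R$ be the root mean square over $B_\rho\times B_R$. Put

$$\Phi_{\omega,g}(u,n)=\Psi(\omega(u+gn)).$$

**Proposition S10.** *Let $\varepsilon>0$ be small and $\theta>0$. For all large $j$, there are $R_0$ and a set $Y\subset Y_j$ with $\mu(Y)\ge0.8$ such that the following holds for arbitrarily large $R^*$. The set $Y$ splits into $O((R^*)^\theta)$ classes, and each $\omega\in Y$ has an element $g(\omega)\in\mathcal A$ within $1/j$ of the identity, such that*

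$$\|\Phi_{\omega,g(\omega)}-\Phi_{\omega',g(\omega')}\|_R\le C\varepsilon,\qquad R_0\le R\le R^*,$$

*whenever $\omega,\omega'$ belong to one class. The constant $C$ does not depend on $\varepsilon$, $\theta$ or $j$.*

*Proof.* Let $\mathcal F$ be a finite $c\varepsilon$-net, in the uniform norm, of the maps $B_1\to\mathfrak c$ with $C^1$ norm at most $C\varepsilon$. For $A\in\mathcal F$, put

$$\Phi^A_{\omega,g}(u,n)=(e^{iA(u/\rho)}\Psi)(\omega(u+gn)).$$

Choose $L\ge2$ with $|\mathcal F|\le L^\theta$.

We claim the following for large $j$. Suppose that $\omega,\omega'\in Y_j$, that $R\ge R_j$, that $g,g'\in\mathcal A$ are within $1/j$ of the identity, and that $\|\Phi_{\omega,g}-\Phi_{\omega',g'}\|_R\le\varepsilon$. Then there are $A\in\mathcal F$ and $D\in\mathfrak a$ with $|D|\le C\varepsilon$ such that

$$\|\Phi^A_{\omega,g}-\Phi_{\omega',g'\exp(-D/R)}\|_{R'}\le\varepsilon/2,\qquad R\le R'\le LR.\tag{S.9}$$

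If not, apply Lemma S9 and Proposition S8 to a sequence of counterexamples. The limit $T(u,n)=e^{iA_0(u)}e^{iDn}$ is unitary for $u\in B_1$. Hence $f(\omega')=(T(y)f)(\omega)$ holds $\nu_y$-almost surely for each $f\in\mathcal H$. Take $f=e^{-iDn}\Psi$, and choose $A\in\mathcal F$ close to $A_0$. By (S.8) and the Lipschitz tests, the left side of (S.9) has limit superior at most $C\varepsilon^2+Cc\varepsilon\le\varepsilon/4$. This contradiction proves the claim.

Take $R_0\ge R_j$ much larger than $j$. By separability, a subset $Y$ of measure at least $0.8$ splits into finitely many classes of $\|\cdot\|_{R_0}$-diameter at most $\varepsilon$, with $g(\omega)=\mathrm{Id}$.

To pass from scale $R$ to $LR$, compare every member of a class with one representative. Correct its matrix as in (S.9), and split the class according to $A$. Members of each new class are within $\varepsilon$ of one another at all scales in $[R,LR]$. The number of classes grows by a factor of at most $L^\theta$.

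The corrections made after scale $R$ have total size $O(\varepsilon/R)$. So the matrices stay within $1/j$ of the identity. By the Lipschitz tests, these corrections change the distances at scales up to $R$ by $O(\varepsilon)$. ∎

We also need a non-concentration bound. By Lemma 2.1 and the maximal ergodic inequality for $N$,

$$\sum_{|I|=2^{-m}}\mu\Big\{\omega:\sup_R\|\Psi_I(\omega\,\cdot)\|_R^4>|I|^{\eta/4}\Big\}\le C2^{m\eta/4}\sum_I\sigma(3I)^2\le C2^{-m\eta/4}.$$

After shrinking $Y$ to a set of measure at least $1/2$, we may therefore assume that

$$\|\Psi_I(\omega\,\cdot)\|_R^2\le C_j|I|^{\eta/8}\qquad\text{for all }\omega\in Y,\ I,\ R.\tag{S.10}$$

## S7 Proof of Theorem 3.1

Identify $N$ with $\mathbb R^p$. Let $K\ge8$ be a large integer, to be fixed at the end. Define

$$\ell_0=1,\qquad\ell_{i+1}=K^{\ell_i+3}\ell_i,\qquad\ell_*=\ell_{p^2+1}.$$

Choose $\varepsilon$ small in terms of $K$, and put $\theta=1/(\ell_*+2)$. Then choose $j$ large. Finally let $a\to\infty$ along values for which $R^*=a^{\ell_*+2}$ is allowed in Proposition S10. Constants in exponents of $a$ will not depend on $K$ unless $K$ is displayed.

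**Step 1: approximate symmetries.** By Fubini's theorem, some orbit visits $Y$ at half of the integer points of $[0,R^*]^p$ or more. Split these points by their classes. Refine the classes so that the matrices $g(\omega)$ in each are within $c/a$ of one another. This gives at most $a^{p^2+2}$ classes.

For a radius $Z\le R^*$, discard the points that have fewer than $a^{-p^2-3}Z^p$ members of their own class within distance $Z$. Tiling by cubes of diameter $Z$ shows that only a fraction $O(1/a)$ is discarded. We do this for the boundedly many radii $Z$ that can occur below, and choose a remaining point $\omega_*\in Y$ as origin.

Put $\Phi=\Phi_{\omega_*,\mathrm{Id}}$. Each member $\omega_*b$ of its class gives an affine map of $N$,

$$\gamma_b(n)=g_bn+b,\qquad g_b=g(\omega_*b)g(\omega_*)^{-1},\qquad|g_b-\mathrm{Id}|\le1/a .$$

We call these maps *letters*. If $w$ is a word of length at most $C_K$ in letters with $|b|\le R$ and their inverses, then

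$$\|\Phi\circ w-\Phi\|_R\le C_K'\varepsilon,\qquad R_0\le R\le R^*/C_K'.\tag{S.11}$$

On the other hand, $\|e^{in}\Psi-\Psi\|\ge c|n|$ for $|n|\le c_1$, with a fixed $c_1>0$. By (S.8), for large $j$, every affine map $w$ and every $R\ge R_0$ satisfy

$$\sup_{n\in B_R}|w(n)-n|=c_1\quad\Longrightarrow\quad\|\Phi\circ w-\Phi\|_R\ge c_2,\tag{S.12}$$

with a fixed $c_2>0$. We take $\varepsilon$ so small that $C_K'\varepsilon<c_2$.

**Step 2: a few letters nearly span the others.** Let $i\le p^2$ be the largest index for which some $i$ letters with $|b|\le a^{\ell_i}$ satisfy

$$\Big|\bigwedge(g_b-\mathrm{Id})\Big|\ge a^{-\ell_i}.$$

The value $i=0$ is allowed. Call these letters *basic*, and put $\ell=\ell_i$ and $\ell'=\ell_{i+1}$. By Cramer's rule, every $g_b-\mathrm{Id}$ with $|b|\le a^{\ell'}$ lies within $a^{\ell-\ell'}$ of a linear combination of the basic ones, with coefficients $O(a^\ell)$.

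**Step 3: commutators.** Let $\mathcal W_1$ be the set of basic letters. Let $\mathcal W_{h+1}$ consist of the commutators of elements of $\mathcal W_h$ with basic letters. Let $\alpha_h$ be the largest distance from the identity of a linear part in $\mathcal W_h$, with $\alpha_h=0$ if the set is empty.

By induction, $\alpha_h=O(a^{-h})$, and the translation parts in $\mathcal W_h$ are $O(a^{\ell-h+1})$. So an element of $\mathcal W_{\ell+2}$ moves the points of $B_{a^\ell}$ by $O(1/a)$. By (S.11) and (S.12), its maximal displacement on $B_R$ cannot reach $c_1$ as $R$ increases to $R^*/C_K'$. Thus

$$\alpha_{\ell+2}=O(1/R^*).$$

There are two cases.

*Case 1: $\alpha_h\ge a^{-K^h\ell}$ for some $h\le\ell+1$.* Take the largest such $h$, and put $m=K^h\ell$. Choose $\gamma_0\in\mathcal W_h$ whose linear part $g_0$ attains $\alpha_h$, and put $S=g_0-\mathrm{Id}$. Since $\alpha_{h+1}<a^{-Km}$, Step 2 gives

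$$|g_0g_b-g_bg_0|=O(a^{\ell-Km})\qquad\text{for }|b|\le a^{\ell'}.$$

Put $w_b=\gamma_0\gamma_b\gamma_0^{-1}\gamma_b^{-1}$.

*Case 2: there is no such $h$.* Then $\alpha_1<a^{-K\ell}$. Step 2 gives $|g_b-\mathrm{Id}|=O(a^{\ell-K\ell})$ for $|b|\le a^{\ell'}$. Put $m=\ell$, $S=\mathrm{Id}$ and $w_b=\gamma_b$.

In both cases, let $\alpha=|S|\ge a^{-m}$, $Z=a^{Km/2}$ and $W=aZ$. For every letter with $|b|\le Z$,

$$w_b(n)=n+t_b+o(1)\quad\text{on }B_{aW},\qquad t_b=Sb+O(a^\ell).\tag{S.13}$$

**Step 4: too many almost periods.** Let $\chi$ be a Schwartz function on $N$ with $\|\chi\|_2=1$ and compactly supported transform. Let $\varsigma$ be the measure on $N^*$ whose density is the squared modulus of the Fourier transform of $W^{-p/2}\chi(n/W)\Phi(u,n)$, averaged over $u\in B_\rho$. It has bounded mass and is supported within $C/W$ of the $N$-spectrum of $\Psi$.

By (S.11), (S.13) and $|t_b|=o(W)$,

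$$\int|e^{i\xi(t_b)}-1|^2\,d\varsigma\le C_K''\varepsilon^2+o(1).$$

By (S.8), the same integral is bounded below by a fixed positive constant when $t_b$ is replaced by any vector of length $c_1$. Take this vector parallel to $Se$, where $|e|=1$ and $|Se|$ is maximal. It follows that

$$\Omega=\{\xi:|S^{\mathsf T}\xi|\ge c_3\alpha\}$$

satisfies $\varsigma(\Omega)\ge c_3$, with a fixed $c_3>0$. For small $\varepsilon$, every letter with $|b|\le Z$ therefore satisfies

$$\Big|\int_\Omega e^{i\xi(t_b)}\,d\varsigma\Big|\ge c_3/2 .$$

There are at least $a^{-C}Z^p$ such letters. For a fraction $a^{-C\ell}$ of them, $t_b-Sb$ is within a small constant of one vector $t_*$. Thickening these integer points, we find that

$$\Big|\int_\Omega e^{i\xi(t_*+Sb)}\,d\varsigma\Big|\ge c_3/4$$

on a set of $b\in B_{2Z}$ of relative measure at least $a^{-C\ell}$. Square this inequality and integrate against a nonnegative majorant of $B_{2Z}$ whose transform is supported in $B_{C/Z}$. We obtain

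$$(\varsigma\times\varsigma)\{(\xi,\xi')\in\Omega^2:|S^{\mathsf T}(\xi-\xi')|\le C/Z\}\ge a^{-C\ell}.\tag{S.14}$$

We now bound the left side from above. Move $\xi$ and $\xi'$ by $O(1/W)$ onto the spectrum of $\Psi$. Since $\Omega$ stays away from $0$, they land in strata with $s\ge0$, where $x$ is a Lipschitz function of $\xi$.

In Case 1, write $g_0=\exp D$ with $D\in\mathfrak a$ small. Then $|S^{\mathsf T}\zeta|$ is comparable to $|D^{\mathsf T}\zeta|$ for all $\zeta$, and $D^{\mathsf T}\xi'$ is a tangent vector at $\xi'$. For fixed $\xi$, Lemma S6 with $\zeta=D^{\mathsf T}\xi$ confines $x(\xi')$ to $C$ intervals of length $C(\alpha Z)^{-c}$. In Case 2, the same conclusion follows from $|\xi-\xi'|\le C/Z$.

Only boundedly many pieces $\Psi_I$ of this length contribute to $\varsigma$ on that set. By (S.10), the left side of (S.14) is therefore at most

$$C_j(\alpha Z)^{-c'}\le C_j\,a^{-c'(K/2-1)\ell}.$$

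The constants $C$ and $c'$ in the exponents depend only on the objects fixed in Sections S2–S5. Choose $K$ with $c'(K/2-1)>C$. Letting $a\to\infty$ contradicts (S.14). This proves Theorem 3.1. ∎

## S8 Proofs of Theorems 3.2 and 3.3 and Corollary 3.1

**Proof of Theorem 3.2.** Finite complex combinations of translates of a dispersed wave are dispersed. So it suffices to show that $v=\operatorname{Re}f$ is centred Gaussian with variance $\|f\|^2/2$.

Partition $J$ into short intervals $I$, and put $v_I=\operatorname{Re}(1_I(x)f)$. Since $\sigma_f$ has no atoms, smooth cutoffs with disjoint supports approximate $1_I$ and $1-1_I$ in $L^2(\sigma_f)$. Theorem 3.1 then gives

$$E[v_Ie^{it(v-v_I)}]=0 .$$

For $\phi(t)=Ee^{itv}$, it follows that

$$\phi'(t)=i\sum_IE\big[v_I(1-e^{-itv_I})e^{itv}\big]=-tE\Big[e^{itv}\sum_Iv_I^2\Big]+O\Big(t^2\sum_IE|v_I|^3\Big).$$

By Lemma 2.1, as the mesh tends to zero, $\sum_Iv_I^2\to\|f\|^2/2$ in $L^2$. Also $\sum_IE|v_I|^3\le C\sum_I\sigma_f(I)^{3/2}\to0$. Hence $\phi'(t)=-t\|f\|^2\phi(t)/2$, which identifies $\phi$. ∎

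**Proof of Theorem 3.3.** First let $F$ be uniform on the torus of coefficients.

The $d$-th tensor powers of at most four pairwise non-proportional vectors are linearly independent. Hence a solution of

$$v^{\otimes d}+w^{\otimes d}=v'^{\otimes d}+w'^{\otimes d}$$

in $\{1,\dots,P\}^q$ either has $\{v,w\}=\{v',w'\}$, or consists of four multiples of one primitive vector. In the latter case, three of the multiples determine the fourth. The number of such solutions is at most

$$\sum_{v\in\{1,\dots,P\}^q}(P/|v|_\infty)^3=O(P^3+P^q\log P)=o(P^{2q}).$$

Therefore, uniformly for $|b_v|\le1$,

$$E\Big|\sum_vb_ve(F(v))\Big|^4\le2\Big(\sum_v|b_v|^2\Big)^2+o(P^{2q}).\tag{S.15}$$

Fix $\delta>0$, and let $f_P$ be the part of $S_P$ with $v_1\ge\delta P$. Then $\|S_P-f_P\|_2^2\le\delta/c_0$. Let $p\in U$ act on the torus by adding to $F$ the form

$$(2\pi)^{-1}P^{-d}\,v_1^d\,p(v_2/v_1).$$

Then $f_P$ is a wave, with $\lambda=(v_1/P)^d\in[\delta^d,1]$ and $x=v_2/v_1\in[0,1/\delta]$. It satisfies $\sigma_{f_P}(I)\le(|I|+1/P)/c_0$.

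Pass to a subsequence along which $F$ and the field of $f_P$ converge jointly in law. The limit is a system in which $F$ is invariant. It contains a wave $f$, and (S.15) gives

$$E|f|^2=\lim E|f_P|^2,\qquad E|f|^4\le2(E|f|^2)^2,\qquad E|f_I|^4\le C|I|^2 .$$

So $f$ is dispersed in almost every ergodic component. By Theorem 3.2, it is circular Gaussian there, with some variance $V$.

Now $2EV^2=E|f|^4\le2(EV)^2$, so $V$ is constant. Hence $f$ is circular Gaussian and independent of $F$, with variance in $[1-\delta/c_0,1]$. Letting $\delta\to0$ shows that $(F,S_P(F))$ converges in law to $(F,\mathcal Z)$, with independent components. This proves the theorem for continuous densities. The general case follows by approximating the density in $L^1$. ∎

**Proof of Corollary 3.1.** Part (1) follows from Theorem 3.3 and the uniform integrability given by (S.15).

For part (2), fix a disc $O$ with rational centre and radius, and an integer $P_0$. Suppose that the set of $F$ with $S_P(F)\notin O$ for all $P\ge P_0$ has positive measure. Theorem 3.3, applied to the uniform distribution on this set, gives a contradiction. The union of these null sets over $O$ and $P_0$ is null. ∎
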